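\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\reg}{\mathrm{reg}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{dof}{Definition}[section]
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\hd}[1]{\medskip\noindent{\bf #1:} }

\begin{document}
\title[Singularities of special K\"ahler spaces]{On the singularities of
normal varieties carrying a special K\"ahler metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a purity theorem for special K\"ahler structures. If such a
structure is given on a normal variety outside an analytic set of
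codimension at least two, then the variety has only quotient singularities
and the structure extends smoothly to the orbifold charts. No integral
lattice, homogeneity or growth condition is assumed. If the structure also
degenerates along a divisor, with finite area and with volume form bounded
from below, then the variety is of klt type; in dimension two it has again
only quotient singularities. As applications, a special K\"ahler cone
without singular divisor is a flat orbifold $\C^n/G$, and a projective
example without singular divisor is a finite quotient of a torus. The purity
theorem fails for indefinite metrics.
\end{abstract}
\maketitle

\section*{Introduction}
Special K\"ahler metrics occur on the bases of algebraic integrable systems
and on the Coulomb branches of $N=2$ supersymmetric field theories \cite{F}.
By a theorem of Lu \cite{Lu} the complete ones are flat. The interesting
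examples are therefore defined on the complement $X-\Sigma$ of an analytic
set in a normal complex space $X$, and one wants to know which pairs
$(X,\Sigma)$ can occur.

In physics $X$ was first expected to be an affine space, cf.\ \cite{T-T}.
Singular spaces were then considered in \cite{A-L-M}, and examples with
quotient singularities were found, see \cite{A-M1}. The locus where the metric
really degenerates is expected to be a divisor, cf.\ \cite{A-M2}. This leads
to the {\em purity problem}: can a special K\"ahler structure have a
singularity of codimension at least two which is not an orbifold point? For
smooth $X$ the answer is no, by Hartogs' theorem. For singular $X$ this
argument breaks down, because the local monodromy group may a priori be
infinite. We show that the answer is still no for all algebraic germs, in
particular for all isolated singularities, see Thm.~\ref{purityThm}. To our
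knowledge this was not known even for surfaces.

The closest earlier results concern bases of Lagrangian fibrations of compact
hyper K\"ahler manifolds. Such a base is log terminal by Matsushita \cite{M}.
It is a projective space by Huybrechts and Xu \cite{H-X} in dimension two and
by the recent preprint \cite{O} in general. These results concern the compact
total space, whose existence presupposes an invariant lattice. We have neither
a lattice nor a total space at our disposal. Singular special K\"ahler metrics
without lattice were studied in complex dimension one by Haydys \cite{Hay}.

In the first section we estimate the volume form of a special K\"ahler metric
of finite area near a normal crossing divisor, see Prop.~\ref{volProp}. In the
second section we show that the area is automatically finite over sets of
codimension two, and deduce that $X$ is of klt type, see Thm.~\ref{kltThm}.
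Here $\Sigma$ may contain divisors. For surfaces this already gives quotient
singularities, see Cor.~\ref{kltCor}. The last section contains the purity
theorem, its consequences for cones and for projective varieties, see
Cor.~\ref{coneCor} and Cor.~\ref{torusCor}, and a counterexample in indefinite
signature.

Two questions are not decided here. We do not treat non-isolated germs which
are not algebraic. At points of a singular divisor in dimension at least three
we obtain klt type, but we do not prove that the singularity is a quotient
singularity.

\tableofcontents

\section{The volume form of a special K\"ahler metric near a normal crossing
divisor}
We fix the following data:
\begin{itemize}
\item[1)] the vector space $V=\C^n\times\C^n$ with coordinates $(q,p)$,
standard norm $|\cdot|$ and symplectic form $\Omega=\sum dq^j\wedge dp_j$;
\item[2)] the Hermitian form $\gamma(u,v)=i\,\Omega(u,\bar v)$, which has
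signature $(n,n)$.
\end{itemize}
A Lagrangian subspace of $V$ is called {\bf positive} if $\gamma$ is positive
definite on it.

\begin{dof}\label{skDef}
A {\bf special K\"ahler structure} on a connected complex $n$-manifold $U$ is
a holomorphic immersion $Z:\tilde U\to V$ of the universal covering, whose
tangent spaces are positive Lagrangian subspaces and which is equivariant with
respect to a homomorphism $\pi_1(U)\to V\rtimes Sp(\R^{2n})$. Its K\"ahler
form is $\omega=\ddb\,\gamma(Z,Z)$.
\end{dof}

A deck transformation changes $\gamma(Z,Z)$ by a pluriharmonic function, so
$\omega$ is defined on $U$. The description by Lagrangian submanifolds, the
potential $\gamma(Z,Z)$ and the coordinates of the next proposition can be
found in \cite{C}. For the equivalence with Freed's intrinsic definition
\cite{F} see \cite{A-C-D}.

\begin{prop}\label{coordProp}
A positive Lagrangian subspace is a graph $p=\tau q$, where $\tau$ is symmetric
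and $\im\tau>0$. For a vector $v=(a,\tau a)$ we have
\begin{equation}\label{gammaEqu}
\gamma(v,v)=2\,a^t(\im\tau)\,\bar a .
\end{equation}
On a special K\"ahler manifold the functions $q^j\circ Z$ are local
coordinates. If $z$ is any system of holomorphic coordinates and
$\omega^n=e^{-\varphi}|dz|^2$, then $\varphi$ is plurisubharmonic.
\end{prop}

Here $dz=dz_1\wedge\dots\wedge dz_n$, and
$|\eta|^2=i^{n^2}\eta\wedge\bar\eta$ for a holomorphic $n$-form $\eta$.

\medskip\pf
The form $\gamma$ vanishes on $\{q=0\}$. Hence a positive Lagrangian subspace
projects isomorphically to the $q$-space, and (\ref{gammaEqu}) is a direct
computation. In the coordinates $q$ we have
$\varphi=-\log\det\im\tau+\mbox{const}$. This is a convex function of the
pluriharmonic matrix $\im\tau$. A change of coordinates adds a pluriharmonic
function to $\varphi$. $\Box$

\medskip
Let $H$ be the upper half plane with coordinate $w=x+iy$, and put
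\[ S=\{0\le x\le 1,\ y\ge 1\}\subset H . \]

\begin{lemma}\label{HarnackLemma}
Let $L(w)$, $w\in H$, be a holomorphic family of positive Lagrangian subspaces.
There is a constant $c>0$ such that $\gamma(v,v)\ge c\,|v|^2/y$ for all
$w\in S$ and $v\in L(w)$.
\end{lemma}

\pf
For $a\ne0$ the function $a^t(\im\tau(w))\bar a$ is positive and harmonic on
$H$. The hyperbolic distance from $i$ to $w\in S$ is at most $1+\log y$.
Harnack's inequality thus gives $\im\tau(w)\ge(ey)^{-1}\im\tau(i)$. By
(\ref{gammaEqu}) we obtain $\gamma(v,v)\ge c'|q(v)|^2/y$. The same estimate
for $p(v)$ follows after applying the real symplectic map
$(q,p)\mapsto(p,-q)$. $\Box$

\medskip
We write $z=e^{2\pi iw}$ and $z^\alpha=e^{2\pi i\alpha w}$ for $\alpha\in\C$.
Let $f:H\to V$ be holomorphic with $f(w+1)=Tf(w)$, $T\in GL(V)$. If
$T=e^{2\pi iR}$, then $f=e^{2\pi iRw}h(z)$ with $h$ holomorphic on the punctured
disc. The Laurent series of $h$ gives a unique expansion
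$f=\sum_\alpha z^\alpha P_\alpha(w)$, in which the $P_\alpha$ are polynomials of
bounded degree and $\alpha$ runs through finitely many cosets of $\Z$.

\begin{lemma}\label{expLemma}
If $\int_S|f|^2\,y^{-1}dx\,dy<\infty$, then $P_\alpha=0$ whenever
$\re\alpha\le0$.
\end{lemma}

\pf
Choose $R$ such that its eigenvalues $\alpha_1,\dots,\alpha_{2n}$ have real
part in $(0,1]$, and a basis in which $R$ is lower triangular. It suffices to
show that the components $h_m$ of $h$ are holomorphic at $0$. Suppose this is
known for $h_1,\dots,h_{m-1}$. Then on $S$ the difference
$f_m-z^{\alpha_m}h_m$ decays exponentially in $y$. So $z^{\alpha_m}h_m$
satisfies the same integrability condition as $f$. On $S$ the function
$|z^{\alpha_m}|$ is comparable to $e^{-2\pi y\re\alpha_m}$. Writing
$h_m=\sum c_\nu z^\nu$ and integrating over $x$ we get
\[ \sum_\nu|c_\nu|^2\int_1^\infty e^{-4\pi(\nu+\re\alpha_m)y}\,\frac{dy}{y}
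<\infty . \]
For $\nu\le-1$ we have $\nu+\re\alpha_m\le0$ and the integral diverges. Hence
$c_\nu=0$. $\Box$

\medskip
Let $\Delta$ be the unit disc, $\Delta^*=\Delta-\{0\}$, and let
$\beta=i\sum dz_j\wedge d\bar z_j$ denote the Euclidean K\"ahler form of a
coordinate system. We call $\int\omega\wedge\beta^{n-1}$ the {\bf area} of
$\omega$. Its local finiteness does not depend on the coordinates.

\begin{prop}\label{volProp}
Consider a special K\"ahler structure of finite area on
$(\Delta^*)^k\times\Delta^{n-k}$. There are constants $C,\delta>0$ such that
near the origin
\[ \omega^n\le C\prod_{j=1}^k|z_j|^{2\delta-2}\;|dz|^2 . \]
\end{prop}

\pf
The universal covering is $H^k\times\Delta^{n-k}$, with $z_j=e^{2\pi iw_j}$
for $j\le k$. The $k$ monodromy transformations are commuting affine maps of
$V$. Regarded as linear maps of $V\oplus\C$ they have commuting logarithms. As
in one variable, this yields a unique expansion
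\begin{equation}\label{ZEqu}
Z=\sum_\alpha z^\alpha P_\alpha .
\end{equation}
Here $\alpha\in\C^k$ runs through finitely many cosets of $\Z^k$, and the
$P_\alpha$ are polynomials of bounded degree in $w_1,\dots,w_k$ whose
coefficients are holomorphic in $z_{k+1},\dots,z_n$.

Fix $j\le k$ and consider
\[ f=\frac{\partial Z}{\partial w_j}
=\sum_\alpha z^\alpha\Big(2\pi i\alpha_j+\frac{\partial}{\partial w_j}\Big)
P_\alpha \]
as a function of $w_j$. It is equivariant under the linear part of the $j$th
monodromy, and it takes values in the tangent spaces of $Z$. By Fubini's
theorem $\int_S\gamma(f,f)\,dx\,dy$ is finite for almost all values of the
other variables. For these values Lemma~\ref{HarnackLemma} and
Lemma~\ref{expLemma} show that $f$ contains no term $z_j^aw_j^m$ with
$\re a\le0$. The coefficient of such a term is holomorphic in the other
variables, so it vanishes identically. Therefore
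\[ \Big(2\pi i\alpha_j+\frac{\partial}{\partial w_j}\Big)P_\alpha=0
\qquad\mbox{if}\quad\re\alpha_j\le0 . \]
Since $P_\alpha$ is a polynomial in $w_j$, this means that $P_\alpha=0$, or
that $\alpha_j=0$ and $P_\alpha$ does not depend on $w_j$.

Now collect the terms of (\ref{ZEqu}) which belong to the same coset and to the
same monomial in $w$. We find that $Z$ is a finite sum of terms
$z^\alpha w^mg(z)$, where $g$ is holomorphic on $\Delta^n$ and for each
$j\le k$
\[ \re\alpha_j>0\qquad\mbox{or}\qquad\alpha_j=m_j=0 . \]
Let $\delta\in(0,1)$ be smaller than all the positive numbers $\re\alpha_j$ in
this finite sum. On the region where all $\re w_j\in[0,1]$ and all
$|z_j|\le1/2$ we then have
\[ \Big|\frac{\partial Z}{\partial z_j}\Big|\le C|z_j|^{\delta-1}\quad(j\le k),
\qquad\Big|\frac{\partial Z}{\partial z_j}\Big|\le C\quad(j>k). \]
The density of $\omega^n$ is a constant multiple of
$\det\gamma(\partial Z/\partial z_j,\partial Z/\partial z_l)$. By Hadamard's
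inequality it is at most $C\prod_j|\partial Z/\partial z_j|^2$. $\Box$

\hd{Remark 1} For bases of projective Calabi Yau and Lagrangian fibrations,
estimates of this type were obtained from asymptotic Hodge theory in
\cite{G-T-Z} and \cite{T-Z}. In Prop.~\ref{volProp} the exponents need not be
rational.

\section{The klt property of a variety with an admissible special K\"ahler
structure}
Let $X$ be a connected normal complex space of dimension $n$ and
$\Sigma\subset X$ a nowhere dense closed analytic subset which contains the
singular points of $X$.

\begin{dof}\label{admDef}
A special K\"ahler structure on $X-\Sigma$ is called {\bf admissible} if there
is a closed analytic set $A\subset X$ of codimension at least two, containing
the singular points, such that every point of $X-A$ has a coordinate
neighborhood $N$ with the following properties:
\begin{itemize}
\item[(i)] $\omega$ has finite area on $N-\Sigma$;
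\item[(ii)] $\omega^n\ge c\,|dz|^2$ on $N-\Sigma$ for some constant $c>0$.
\end{itemize}
\end{dof}

These conditions concern only the general points of the divisors contained in
$\Sigma$. If $\Sigma$ has codimension at least two, then every special K\"ahler
structure is admissible, with $A=\Sigma$. For the flat metric
$|d(z^{1/d})|^2$ on $\C^*$, $d\in\R-\{0\}$, conditions (i) and (ii) together
say $d\ge1$. This is the usual unitarity bound for the scaling dimension $d$
of $z$.

\begin{prop}\label{areaProp}
Consider an admissible special K\"ahler structure on $X-\Sigma$ and a
resolution of singularities $\pi:Y\to X$. Then $\pi^*\omega$ has finite area in
a neighborhood of every point of $Y$.
\end{prop}

\pf
A given point of $X$ has a connected neighborhood $W$ with a finite surjective
holomorphic map $\rho:W\to B$ onto a ball in $\C^n$. By (i) and the theorem of
Skoda and El Mir, see \cite{D2} Ch.~III, the trivial extension of $\omega$ to
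$W-A$ is a closed positive current. Its direct image is a closed positive
$(1,1)$-current on $B-\rho(A)$. Since $\rho(A)$ is analytic of codimension at
least two, this current extends to a closed positive current on $B$, see
\cite{Har}. Hence it equals $\ddb v$ for a plurisubharmonic function
$v\not\equiv-\infty$ on $B$.

Outside a nowhere dense analytic subset of $B$ the map $\rho$ is an unramified
covering whose sheets avoid $\Sigma$. There $\ddb v$ is the sum of the forms
$\omega$ on the various sheets. Consequently
$\pi^*\omega\le\ddb(v\circ\rho\circ\pi)$ outside a nowhere dense analytic
subset of $\pi^{-1}(W)$. The function $v\circ\rho\circ\pi$ is plurisubharmonic
and not identically $-\infty$, so the right hand side has locally finite mass.
$\Box$

\medskip
A germ $(X,x)$ is called {\bf algebraic} if it is isomorphic to the analytic
germ of an algebraic variety. By Artin's theorem \cite{Ar} every isolated
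singularity is algebraic. A normal algebraic variety is {\bf of klt type} at
$x$ if, on a Zariski neighborhood of $x$, there is an effective $\Q$-divisor
$D$ such that $K_X+D$ is $\Q$-Cartier and $(X,D)$ is Kawamata log terminal.
If $\sigma$ generates $\cO(m(K_X+D))$ at $x$, then the last condition holds
near $x$ if and only if the measure $|\sigma|^{2/m}$ on $X_\reg$ has finite
mass near $x$. This is seen by pulling back to a log resolution.

\begin{thm}\label{kltThm}
Let $X$ be a normal algebraic variety and suppose that an analytic
neighborhood of $x\in X$ carries an admissible special K\"ahler structure.
Then $X$ is of klt type at $x$.
\end{thm}

Neither $\Sigma$ nor the special K\"ahler structure is assumed to be algebraic.

\hd{Remark 2} For $\Q$-Gorenstein varieties it is known that a volume form of
finite mass with nonnegative Ricci current forces log terminal singularities,
cf.\ \cite{BBEGZ}. We do not know in advance that $K_X$ is $\Q$-Cartier. The
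boundary $D$ will be constructed by Demailly's method \cite{D1} of
approximating a plurisubharmonic function by means of $L^2$ holomorphic
functions.

\medskip\pf
We may assume that $X$ is affine. Choose regular functions $t_1,\dots,t_n$ with
$\eta=dt_1\wedge\dots\wedge dt_n\not\equiv0$, and a regular function
$g\not\equiv0$ such that $\{g\ne0\}$ is smooth and contains no zero of $\eta$.
Then $K=\operatorname{div}\eta$ is an effective canonical Weil divisor. Let $W$
be a connected, relatively compact Stein neighborhood of $x$ on which the
admissible structure is given, and let $Q\subset W$ be a compact neighborhood
of $x$. The set $W^0=W\cap\{g\ne0\}$ is a Stein manifold.

In local coordinates on $W_\reg$ write $\omega^n=e^{-\varphi}|dz|^2$ and
$\eta=b\,dz$. By Prop.~\ref{coordProp} the function $\varphi$ is
plurisubharmonic outside $\Sigma$. By (ii) it is locally bounded from above
outside $A$. So it extends as a plurisubharmonic function, first across
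$\Sigma-A$ and then across $A\cap W_\reg$, which has codimension at least two.
We define a plurisubharmonic function $\psi$ on $W^0$ by
\[ \omega^n=e^{-\psi}|\eta|^2,\qquad\mbox{i.e.}\qquad\psi=\varphi+\log|b|^2 . \]

\begin{lemma}\label{intLemma}
For all sufficiently large $m$ we have
$\int_{Q\cap W^0-\Sigma}e^{-\psi/m}\,\omega^n<\infty$.
\end{lemma}

\pf
Over a neighborhood of $Q$ choose a resolution $\pi$ which is an isomorphism
outside $\Sigma\cup\{g=0\}$ and for which the preimage of this set is a normal
crossing divisor. Consider a polydisc in which the divisor is
$\{z_1\cdots z_k=0\}$. There $\pi^*\eta$ is a unit times
$z_1^{a_1}\cdots z_k^{a_k}\,dz$. After shrinking the polydisc,
Prop.~\ref{areaProp} and Prop.~\ref{volProp} give
\[ \pi^*\omega^n\le C\prod_{j\le k}|z_j|^{2\delta-2}|dz|^2,
\qquad\mbox{hence}\qquad
e^{-\psi\circ\pi}\le C\prod_{j\le k}|z_j|^{-2(a_j+1)} . \]
Thus $\pi^*(e^{-\psi/m}\omega^n)$ is integrable as soon as $m\delta>a_j+1$ for
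all $j$. Finitely many such polydiscs cover $\pi^{-1}(Q)$. $\Box$

\medskip
Fix such an $m\ge2$. Let $f_1,\dots,f_N$ be regular functions which generate
the ideal $\cO(-mK)$ of functions $f$ with $\operatorname{div}f\ge mK$.

\begin{lemma}\label{OTLemma}
There is a constant $c>0$ such that
$\sum_l|f_l|^2\ge c\,e^{(m+1)\psi}$ on $Q\cap W^0$.
\end{lemma}

\pf
Let $\mathcal H$ be the Hilbert space of holomorphic functions $f$ on $W^0$
with
\[ \|f\|^2=\int_{W^0}|f|^2e^{-(m+1)\psi}|\eta|^2<\infty . \]
In local coordinates on $W_\reg$ the integrand equals
$|f/b^m|^2e^{-(m+1)\varphi}|dz|^2$. As $\varphi$ is locally bounded from above,
$f/b^m$ is locally square integrable and hence holomorphic across $\{g=0\}$.
By normality $f$ extends to a section of $\cO(-mK)$ over $W$.

The inclusion $\mathcal H\to\Gamma(W,\cO(-mK))$ is continuous by the closed
graph theorem. The map $\cO(W)^N\to\Gamma(W,\cO(-mK))$ given by the $f_l$ is
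surjective by Cartan's Theorem B, and therefore open. It follows that
\begin{equation}\label{boundEqu}
|f|^2\le C\,\|f\|^2\sum_l|f_l|^2\qquad\mbox{on $Q$, for all }f\in\mathcal H .
\end{equation}

We now use the theorem of Ohsawa and Takegoshi \cite{O-T} in the following
form. Let $M$ be a Stein manifold, $\chi$ a plurisubharmonic function and $s$ a
bounded holomorphic function on $M$ with $ds\ne0$ along $M'=\{s=0\}$. For every
holomorphic form $\theta$ of top degree on $M'$ with
$\int_{M'}|\theta|^2e^{-\chi}<\infty$ there is a holomorphic form $\Theta$ of
top degree on $M$ such that $\Theta=\theta\wedge ds$ along $M'$ and
\[ \int_M|\Theta|^2e^{-\chi}\le C\int_{M'}|\theta|^2e^{-\chi}, \]
where $C$ depends only on $\sup|s|$.

Let $y\in Q\cap W^0$ with $\psi(y)>-\infty$. The functions $s_j=t_j-t_j(y)$ are
bounded independently of $y$, and their differentials are independent at every
point of $W^0$. On the discrete set $\{s_1=\dots=s_n=0\}$ prescribe the value
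$1$ at $y$ and $0$ elsewhere, and apply the theorem $n$ times with
$\chi=(m+1)\psi$. This produces a form $f\eta$ with $f(y)=1$ and
$\|f\|^2\le Ce^{-(m+1)\psi(y)}$, where $C$ does not depend on $y$. Evaluating
(\ref{boundEqu}) at $y$ proves the lemma. $\Box$

\medskip
By Lemma~\ref{OTLemma} and Lemma~\ref{intLemma},
\[ \int_{Q\cap W^0}\Big(\sum_l|f_l|^2\Big)^{-1/m}|\eta|^2
\le C\int_{Q\cap W^0-\Sigma}e^{-\psi/m}\omega^n<\infty . \]
Since $m\ge2$, the average of $|\sum c_lf_l|^{-2/m}$ over the unit vectors
$(c_l)\in\C^N$ is a finite constant times $(\sum|f_l|^2)^{-1/m}$. So there is a
linear combination $f=\sum c_lf_l\not\equiv0$ with
\[ \int_{Q\cap W^0}|f|^{-2/m}|\eta|^2<\infty . \]
Put $D=\frac1m\operatorname{div}f-K$. This $\Q$-divisor is effective, and
$\cO(m(K+D))$ is generated by $\sigma=\eta^m/f$. We have just shown that
$|\sigma|^{2/m}$ has finite mass near $x$. Hence $(X,D)$ is klt near $x$, and
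Thm.~\ref{kltThm} is proven. $\Box$

\begin{cor}\label{kltCor}
Let $(X,x)$ be a normal algebraic germ with an admissible special K\"ahler
structure. Then:
\begin{itemize}
\item[(i)] $(X,x)$ is a rational singularity, in particular Cohen-Macaulay.
\item[(ii)] There are arbitrarily small neighborhoods $W$ of $x$ for which
$\pi_1(W_\reg)$ is finite.
\item[(iii)] If $n=2$, then $(X,x)\cong(\C^2/G,0)$ for a finite group
$G\subset GL(2,\C)$.
\end{itemize}
\end{cor}

\pf
All three statements hold at a point of a klt pair $(X,D)$. For (i) see
\cite{K-M} Thm.~5.22, and for (iii) see \cite{K-M} Prop.~4.11 and Prop.~4.18.
Statement (ii) is Braun's theorem \cite{Br} on the finiteness of the regional
fundamental group. $\Box$

\hd{Example 1} Condition (ii) of Def.~\ref{admDef} cannot be omitted. Every
normal germ admits a finite map onto a ball in $\C^n$. Outside the preimage of
the branch locus, the pull back of the flat structure is a special K\"ahler
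structure of finite area. Its volume form vanishes along the ramification
divisor.

\section{The purity theorem and the special K\"ahler spaces without singular
divisor}

\begin{thm}\label{purityThm}
Let $X$ be a normal complex space and $\Sigma\subset X$ a closed analytic set
of codimension at least two which contains the singular points. Suppose that
$X-\Sigma$ carries a special K\"ahler structure. Let $x\in X$ be a point at
which the germ of $X$ is algebraic, for instance an isolated singularity. Then
$(X,x)\cong(\C^n/G,0)$ for a finite group $G\subset GL(n,\C)$ acting freely in
codimension one, and the pull back of the special K\"ahler structure extends to
a special K\"ahler structure on a neighborhood of $0$ in $\C^n$.
\end{thm}

\pf
The structure is admissible. By Cor.~\ref{kltCor} there is a connected
neighborhood $W$ of $x$ such that $\pi_1(W-\Sigma)=\pi_1(W_\reg)$ is finite.
By the theorem of Grauert and Remmert the universal covering of $W-\Sigma$
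extends to a finite Galois covering $W'\to W$ with $W'$ normal. The preimage
$\Sigma'$ of $\Sigma$ has codimension at least two. Choose $x'\in W'$ over $x$
and let $G$ be its stabilizer, so that $(X,x)=(W',x')/G$.

The immersion $Z=(q,p)$ is single valued on $W'-\Sigma'$ and extends
holomorphically to $W'$ by normality. We may assume $Z(x')=0$. By
Prop.~\ref{coordProp} the $q^j$ are local coordinates at all points of
$W'-\Sigma'$. If $h$ is holomorphic near $x'$, then $\partial h/\partial q^j$
is holomorphic outside $\Sigma'$ and again extends by normality. We obtain
commuting derivations $\partial_j$ of the local ring $\cO=\cO_{W',x'}$ with
$\partial_jq^l=\delta_j^l$. The Taylor map
\[ \cO\to\C[[\xi_1,\dots,\xi_n]],\qquad
h\mapsto\sum_\nu\frac{(\partial^\nu h)(x')}{\nu!}\,\xi^\nu \]
is a local homomorphism which sends $q^j$ to $\xi_j$. It induces a surjection
from the completion $\hat\cO$ onto $\C[[\xi]]$. Since $\hat\cO$ is a domain of
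dimension $n$, this surjection is an isomorphism. Hence $W'$ is smooth at $x'$
and the $q^j$ are coordinates there. By Cartan's lemma the action of $G$ is
linear in suitable coordinates. It is free outside $\Sigma'$.

The matrix $\tau=\partial p/\partial q$ is holomorphic and symmetric near $x'$,
and $\im\tau>0$ outside $\Sigma'$. For $a\in\C^n-\{0\}$ the pluriharmonic
function $a^t(\im\tau)\bar a$ is nonnegative and not identically zero. By the
minimum principle it is positive. So $Z$ is an immersion with positive
Lagrangian tangent spaces on a full neighborhood of $x'$. $\Box$

\hd{Remark 3} The use of derivations to detect smoothness goes back to Zariski,
see \cite{Li}. The passage to a covering, \'etale in codimension one, on which
a flat bundle becomes trivial follows Greb, Kebekus and Peternell
\cite{G-K-P}.

\hd{Example 2} Orbifold points do occur, and they need not be flat. For
$F=\frac i2((q^1)^2+(q^2)^2)+(q^1)^4$ the graph $p=dF$ is a special K\"ahler
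manifold near $0$. It is invariant under $-1\in Sp(\R^4)$, so the structure
descends to a punctured neighborhood of the vertex of $\C^2/\{\pm1\}$.

\medskip
By a {\bf cone} we mean a normal affine variety $X$ with an algebraic action
$\lambda_t$ of $\C^*$ and a point $o$ such that $\lambda_t(y)\to o$ as $t\to0$
for every $y\in X$. A special K\"ahler structure on the complement of an
invariant set $\Sigma$ is called {\bf scale invariant} if there is
$\kappa\in\R$ with $\lambda_t^*\omega=t^{2\kappa}\omega$ for all $t>0$.

\begin{cor}\label{coneCor}
Let $X$ be a cone with a scale invariant special K\"ahler structure on
$X-\Sigma$. If $\Sigma$ has codimension at least two, then $X$ is
biholomorphically isometric to a flat orbifold $\C^n/G$, where $G\subset U(n)$
is finite.
\end{cor}

\pf
By Thm.~\ref{purityThm}, $\omega$ is a smooth orbifold metric on $X$. As $t\to0$
the maps $\lambda_t$ send any compact set into arbitrarily small neighborhoods
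of $o$. The volume of the image tends to zero, so $\kappa>0$. The curvature
tensor satisfies $|R|(\lambda_ty)=t^{-2\kappa}|R|(y)$ and is bounded near $o$.
Hence $R=0$, and a metric ball $B$ around $o$ is isomorphic to a ball around the
vertex of $\C^n/G$. On $B$ the homothety $\lambda_{1/2}$ is induced by a linear
similarity of $\C^n$ with ratio $2^{-\kappa}$ which normalizes $G$. Since $X$ is
the increasing union of the sets $\lambda_{1/2}^{-k}(B)$, $k\ge0$, the
isomorphism extends equivariantly to all of $X$. $\Box$

\begin{cor}\label{torusCor}
Let $X$ be a normal projective variety with a special K\"ahler structure on the
complement of a subvariety of codimension at least two. Then the metric is flat
and $X$ is the quotient of a complex torus by a finite group.
\end{cor}

\pf
By Thm.~\ref{purityThm}, $X$ is a compact orbifold whose charts are special
K\"ahler manifolds. Lu \cite{Lu} proved the following local facts about the
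scalar curvature $s$ of such a manifold: it is nonnegative, it vanishes only
where the curvature tensor vanishes, and its Laplacian is at least $c_ns^2$ for
a constant $c_n>0$. At a point where $s$ is maximal this forces $s=0$. So $X$
is a compact flat K\"ahler orbifold. Such an orbifold is a quotient of $\C^n$
by a crystallographic group of holomorphic isometries, and the claim follows
from Bieberbach's theorem. $\Box$

\hd{Example 3} Thm.~\ref{purityThm} is false if in Def.~\ref{skDef} we only
require that $\gamma$ be nondegenerate on the tangent spaces. Identify $V$,
$n=2$, with $S^3\C^2$, equipped with its real structure and the
$SL(2,\R)$-invariant symplectic form $\Omega(u^3,v^3)=\det(u,v)^3$. The
Hermitian form $h(u)=i\det(u,\bar u)$ on $\C^2$ has signature $(1,1)$. On the
domain $\{h>0\}$ the map $Z(u)=u^3$ is an equivariant Lagrangian immersion with
$\gamma(Z,Z)=-h^3$. The Levi form of this function has signature $(1,1)$.

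Let $\Gamma\subset SL(2,\R)$ be a torsion free cocompact lattice. Then
$U=\{h>0\}/\Gamma$ is the complement of the zero section in a line bundle $L$
of degree $g-1$ over the curve $H/\Gamma$, whose genus is $g\ge2$. Inversion in
the fibres identifies $U$ with the complement of the zero section in $L^{-1}$.
This section can be contracted. So $U$ is the regular part of a normal affine
surface with one singular point. The exceptional curve has positive genus, so
the singularity is not rational, and in particular it is not a quotient
singularity.

\begin{thebibliography}{BBEGZ}
\bibitem[A-C-D]{A-C-D} D.V.~Alekseevsky, V.~Cort\'es, C.~Devchand,
{\em Special complex manifolds}, J.~Geom.\ Phys.\ {\bf 42} (2002).
\bibitem[A-L-M]{A-L-M} P.C.~Argyres, Y.~L\"u, M.~Martone,
{\em Seiberg-Witten geometries for Coulomb branch chiral rings which are not
freely generated}, J.~High Energy Phys.\ (2017).
\bibitem[A-M1]{A-M1} P.C.~Argyres, M.~Martone, {\em Coulomb branches with
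complex singularities}, J.~High Energy Phys.\ (2018).
\bibitem[A-M2]{A-M2} P.C.~Argyres, M.~Martone, {\em Towards a classification
of rank $r$ $N=2$ SCFTs. Part II: special K\"ahler stratification of the
Coulomb branch}, J.~High Energy Phys.\ (2020).
\bibitem[Ar]{Ar} M.~Artin, {\em Algebraic approximation of structures over
complete local rings}, Publ.\ Math.\ IH\'ES {\bf 36} (1969).
\bibitem[BBEGZ]{BBEGZ} R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj,
A.~Zeriahi, {\em K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log
Fano varieties}, J.~reine angew.\ Math.\ {\bf 751} (2019).
\bibitem[Br]{Br} L.~Braun, {\em The local fundamental group of a Kawamata log
terminal singularity is finite}, Invent.\ Math.\ {\bf 226} (2021).
\bibitem[C]{C} V.~Cort\'es, {\em On hyper K\"ahler manifolds associated to
Lagrangian K\"ahler submanifolds of $T^*\C^n$}, Trans.\ Amer.\ Math.\ Soc.\
{\bf 350} (1998).
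\bibitem[D1]{D1} J.-P.~Demailly, {\em Regularization of closed positive
currents and intersection theory}, J.~Algebraic Geom.\ {\bf 1} (1992).
\bibitem[D2]{D2} J.-P.~Demailly, {\em Complex analytic and differential
geometry}, online book, Institut Fourier, Grenoble.
\bibitem[F]{F} D.S.~Freed, {\em Special K\"ahler manifolds}, Comm.\ Math.\
Phys.\ {\bf 203} (1999).
\bibitem[G-K-P]{G-K-P} D.~Greb, S.~Kebekus, Th.~Peternell, {\em \'Etale
fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients
of abelian varieties}, Duke Math.\ J.\ {\bf 165} (2016).
\bibitem[G-T-Z]{G-T-Z} M.~Gross, V.~Tosatti, Y.~Zhang, {\em Gromov-Hausdorff
collapsing of Calabi-Yau manifolds}, Comm.\ Anal.\ Geom.\ {\bf 24} (2016).
\bibitem[Har]{Har} R.~Harvey, {\em Removable singularities for positive
currents}, Amer.\ J.\ Math.\ {\bf 96} (1974).
\bibitem[Hay]{Hay} A.~Haydys, {\em Isolated singularities of affine special
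K\"ahler metrics in two dimensions}, Comm.\ Math.\ Phys.\ {\bf 340} (2015).
\bibitem[H-X]{H-X} D.~Huybrechts, C.~Xu, {\em Lagrangian fibrations of
hyperk\"ahler fourfolds}, J.~Inst.\ Math.\ Jussieu {\bf 21} (2022).
\bibitem[K-M]{K-M} J.~Koll\'ar, S.~Mori, {\em Birational geometry of algebraic
varieties}, Cambridge University Press, 1998.
\bibitem[Li]{Li} J.~Lipman, {\em Free derivation modules on algebraic
varieties}, Amer.\ J.\ Math.\ {\bf 87} (1965).
\bibitem[Lu]{Lu} Z.~Lu, {\em A note on special K\"ahler manifolds}, Math.\
Ann.\ {\bf 313} (1999).
\bibitem[M]{M} D.~Matsushita, {\em On fibre space structures of a projective
irreducible symplectic manifold}, Topology {\bf 38} (1999).
\bibitem[O-T]{O-T} T.~Ohsawa, K.~Takegoshi, {\em On the extension of $L^2$
holomorphic functions}, Math.\ Z.\ {\bf 195} (1987).
\bibitem[O]{O} OpenAI, {\em Projective-space bases of Lagrangian fibrations},
preprint (2026), github.com/openai/math.
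\bibitem[T-T]{T-T} Y.~Tachikawa, S.~Terashima, {\em Seiberg-Witten geometries
revisited}, J.~High Energy Phys.\ (2011).
\bibitem[T-Z]{T-Z} V.~Tosatti, Y.~Zhang, {\em Collapsing hyperk\"ahler
manifolds}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ {\bf 53} (2020).
\end{thebibliography}
\end{document}
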